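\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[breaklinks]{hyperref}

\theoremstyle{definition}
\newtheorem{nthm}{Theorem}[section]
\newtheorem{nlemma}[nthm]{Lemma}
\newtheorem{nprop}[nthm]{Proposition}
\newtheorem{defi}[nthm]{Definition}
\newtheorem{eg}[nthm]{Example}
\newtheorem{remark}[nthm]{Remark}
\newtheorem{intthm}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
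\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On the quantum differential equations for Fano zero loci of homogeneous vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong form of the modified Gamma Conjecture $1$ for the smooth zero loci of any globally generated homogeneous vector bundle $E$ on any flag variety $Y$, provided $c_1(Y)-c_1(E)$ is ample. There is no restriction on the dimension, the Fano index or the rank of $E$. The proof uses neither a mirror nor a formula for the $J$-function. We let the defining section vary polynomially along a rational curve. The Gamma class then appears as an Ap\'ery-like limit of volumes of spaces of maps, and its flat section decays at the predicted rate because volumes are positive.
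\end{abstract}

\section{Introduction}

\begin{defi}
The Gamma class of a complex vector bundle $V$ with Chern roots $\delta_j$ is $\Gamma_V:=\prod_j\Gamma(1+\delta_j)$. For a complex manifold $X$ we write $\Gamma_X:=\Gamma_{TX}$.
\end{defi}

Let $X$ be a Fano manifold and let $J(t)$ be its $J$-function along the anticanonical line. Gamma Conjecture $1$ of Galkin--Golyshev--Iritani \cite{GGI} predicts that
\begin{equation}\label{eq:limit}
\lim_{t\to\infty}\frac{J(t)}{\langle J(t),pt\rangle}=\Gamma_X .
\end{equation}
This is known for Grassmannians \cite{GGI}, Fano threefolds of Picard rank $1$ \cite{GZ}, Fano complete intersections in projective space \cite{GI,SS,Ke} and del Pezzo surfaces \cite{HKLY}. Chow \cite{Chow} proved it for all flag varieties. Blow-ups of projective space along linear subspaces are treated in \cite{Yang}, Milnor hypersurfaces in \cite{HKLS}, and a hyperplane theorem is proven in \cite{GI}. Hugtenburg \cite{Hug} verified \eqref{eq:limit} for a family of non-K\"ahler monotone manifolds, by turning it into a limit of Taylor coefficients.

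However, Galkin--Hu--Iritani--Ke--Li--Su \cite{GHIKLS} found toric Fano manifolds for which \eqref{eq:limit} fails. They proposed a corrected conjecture, and proved it in the toric case. To state it, write the quantum period as $\langle J(t),pt\rangle=\sum_k g_kt^k$ and put
\begin{equation}
T:=\limsup_{k\to\infty}|k!\,g_k|^{1/k}.
\end{equation}
Define $s_X(t)\in H^*(X)$ by requiring that, for all $\alpha\in H^*(X)$,
\begin{equation}\label{eq:sX}
\int_X s_X(t)\,\alpha=\int_X\Gamma_X\,t^{-c_1}\alpha+\sum_{\beta\neq0}t^{c_1(\beta)}\Big\langle\frac{\Gamma_X\,t^{-c_1}}{-1-\psi},\,\alpha\Big\rangle_{0,2,\beta}.
\end{equation}
Up to multiplying each graded piece by a power of $t$, this is the flat section of the quantum connection attached to $\Gamma_X$ in \cite{GGI}, evaluated at $z=1/t$. Following \cite[Section~5]{GHIKLS}:

\begin{defi}
We say that $X$ satisfies the \emph{modified Gamma Conjecture $1$} (in its strong form) if, for some $m$,
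\begin{equation}
\|s_X(t)\|=O(t^me^{-Tt})\qquad\text{as }t\to+\infty.
\end{equation}
\end{defi}

Our main result is:

\begin{intthm}\label{thm:main}
Let $Y=\sG/\sP$ be a flag variety and let $E$ be a globally generated homogeneous vector bundle on $Y$ such that $c_1(Y)-c_1(E)$ is ample. Let $X$ be a component, of positive dimension, of the zero locus of a transverse section of $E$. Then $X$ satisfies the modified Gamma Conjecture $1$.
\end{intthm}

The bundle $E$ need not be ample or completely reducible. When $Y$ has Picard rank $1$, the ampleness assumption says only that $X$ is Fano. As a consequence we obtain the weak form \cite[Conjecture~1.4]{GHIKLS}:

\begin{intthm}\label{thm:weak}
Let $X$ be as in Theorem \ref{thm:main}. Suppose that $T$ is a simple eigenvalue of $c_1\star$ and that all other eigenvalues have smaller real part. Then \eqref{eq:limit} holds.
\end{intthm}

\begin{eg}
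Theorem \ref{thm:main} applies to flag varieties and to Fano complete intersections in Grassmannians of any Lie type. Writing $S$ for the tautological bundle, it also applies to:
\begin{enumerate}[label=(\roman*)]
\item the Fano fourfolds of K\"uchle \cite{Kuc}, and all other smooth Fano zero loci of the expected dimension of globally generated homogeneous bundles on Grassmannians;
\item the variety of linear spaces of a given dimension on a general complete intersection, whenever it is Fano of the expected dimension (here $E=\bigoplus_j\Sym^{d_j}S^*$);
\item the moduli space of stable rank $2$ bundles with fixed odd determinant on a curve of genus $g\geq2$. For a hyperelliptic curve this is a zero locus of $(\Sym^2S^*)^{\oplus2}$ on $\Gr(g-1,2g+2)$ by \cite{DR}, and the conjecture is deformation invariant.
\end{enumerate}
\end{eg}

\begin{remark}
The spectral assumption in Theorem \ref{thm:weak} cannot be dropped. Let $U=\Sym^n\CC^{n+1}$. Then $\PP_{\PP^n}(\cO\oplus\cO(n))$ is a zero locus of $E=(U/\cO(-n))\boxtimes\cO(1)$ on $Y=\PP^n\times\PP(U\oplus\CC)$, and $c_1(Y)-c_1(E)=(1,2)$. For even $n\geq4$ these are the counterexamples to \eqref{eq:limit} from \cite{GHIKLS}.
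\end{remark}

\begin{remark}
We do not prove the conjecture for arbitrary Fano manifolds. The proof needs a torus acting, with finitely many fixed points, on the total space of the family of zero loci. No symmetry of $X$ itself is required.
\end{remark}

\subsection{Rephrasing the conjecture as an inequality}

In Section \ref{sect:qde} we define a function $Z(\tau;\xi)$ of a K\"ahler parameter $\tau\in H^2(Y;\RR)=\RR^\rho$ and an equivariant parameter $\xi$. It satisfies $Z(c_1\log t;0)=\int s_X(t)$ when the zero locus is connected. Let $g_\gamma$ be the part of the quantum period coming from curves of class $\gamma\in H_2(Y)$. We deduce Theorem \ref{thm:main} from:

\begin{intthm}\label{thm:ineq}
For each $\xi$ in a non-empty open set of real parameters, the function $Z(\,\cdot\,;\xi)$ is non-negative, and there is a constant $C$ such that for all effective $\gamma$,
\begin{equation}
g_\gamma\int_{\tau\geq0}e^{\tau\cdot\gamma}Z(\tau;\xi)\,d\tau\leq C(1+|\gamma|)^C .
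\end{equation}
\end{intthm}

The proof uses pairs $(f,M)$, where $f:\PP^1\to Y$ is a map and $M(x)$ is a polynomial family of sections of $E$ such that $M(x)$ vanishes at $f(x)$. Curves in $X$ can be badly obstructed, but these pairs are unobstructed once $\deg M$ is large. Their volumes are therefore positive, and they are computed by Gromov--Witten invariants (Section \ref{sect:maps}).

Fixing a long jet of $(f,M)$ at $x=0$ splits such a volume into a truncated Gamma class and a remainder. In the limit, the remainder at each fixed point of $Y$ is the Laplace transform of a compactly supported measure. Givental's recursion shows that the remainders at adjacent fixed points agree on infinitely many parallel hyperplanes. Hence they are all equal, and this identifies the Gamma class (Section \ref{sect:gamma}). The inequality comes from gluing on the curves counted by $g_\gamma$ (Section \ref{sect:glue}).

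\begin{remark}
Graph spaces, their localisation formula and the recursion are due to Givental \cite{Giv}. Braverman \cite{Bra} interpreted the $J$-function of a flag variety as a volume of spaces of based quasimaps. The idea that Gamma classes are regularised volumes of spaces of loops or discs appears in \cite{GLO,GGI}. The truncated product we use is the one in \cite[Section~2]{Hug}. For the asymptotics of the coefficients of $J(t)$, see also \cite{Hau,LKH}. The uniqueness step is an elementary case of Carlson's theorem.
\end{remark}

\section{Quantum differential equations}\label{sect:qde}

Take $\sG$ semisimple and simply connected. Let $L_1,\dots,L_\rho$ be the fundamental line bundles on $Y$, and put $V_i=H^0(Y,L_i)^*$, so that $Y\subset\prod_i\PP(V_i)$. The $L_i$ identify $H^2(Y;\RR)$ with $\RR^\rho$ and the effective curve classes with $\NN^\rho$. Inequalities between vectors are meant componentwise, $|\cdot|$ is the Euclidean norm, and $\one=(1,\dots,1)$. Put
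\[
n=\dim Y,\qquad r=\operatorname{rk}E,\qquad W=H^0(Y,E),\qquad c=c_1(Y)-c_1(E)\geq\one .
\]

Let $\TT$ be the product of a maximal torus of $\sG$ with a copy of $\CC^*$ which scales $E$ and $W$. We write the equivariant parameter as $\xi=(\xi_0,\lambda)$ and put $\xi[a]=(\xi_0,\lambda+a)$. Weights are linear functions of $\xi$. For a representation $U$ with weights $u$, put $e_k(U)=\prod_u(u+k)$.

A class $\tau\in H^2(Y)$ is lifted to equivariant cohomology using the $\sG$-linearisations, and $\tau_y$ is its restriction to a fixed point $y$. We write $w$ for the weights of $T_yY$ and $\chi$ for those of $E_y$. Then
\begin{equation}\label{eq:Gammay}
\sum_ww-\sum_\chi\chi=c_y-r\lambda,\qquad\text{and we put}\qquad\Gamma_y(\xi):=\frac{\prod_w\Gamma(1+w)}{\prod_\chi\Gamma(1+\chi)}.
\end{equation}
Let $\cU$ be the set of $\xi$ with $\lambda\in\CC$ arbitrary and $\xi_0$ in a small ball about $0$. We choose the ball so that all $c_y$, and all weights of the $T_yY$ and $V_i$, have modulus less than $\frac14$.

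Let $\cE'$ be the vector bundle on $\overline M_{0,2}(Y,\beta)$ with fibre $H^0(C,f^*E(-p_1))$. For $\alpha\in H^*_\TT(Y)$, put $J_0^\alpha=\alpha$ and
\begin{equation}
J^\alpha_\beta(\xi,z)=\ev_{1*}\frac{e(\cE')\,\ev_2^*\alpha}{z-\psi_1}\qquad(\beta\neq0).
\end{equation}
The classes $J_\beta:=J_\beta^1$ are the coefficients of the twisted $J$-function. We write $J_\beta(y;\xi,z)$ for the restriction to $y$.

\begin{defi}
Put $Z:=Z^1$, where
\begin{equation}\label{eq:Z}
Z^\alpha(\tau;\xi):=\int_Ye(E)\,\frac{\Gamma_Y}{\Gamma_E}\,e^{-\tau}\sum_\beta e^{\tau\cdot\beta}J^\alpha_\beta(\xi,-1).
\end{equation}
\end{defi}

The twisted quantum differential equation \cite{Giv,Pan} gives, for $h\in H^2(Y)$,
\begin{equation}\label{eq:qde}
\partial_hZ^\alpha=-Z^{h\star_\tau\alpha},\qquad h\star_\tau\alpha=h\alpha+\sum_{\beta\neq0}(h\cdot\beta)\,e^{\tau\cdot\beta}\ev_{1*}\big(e(\cE')\ev_2^*\alpha\big).
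\end{equation}
The operator $h\star_\tau$ is homogeneous of degree $1$ when $\xi$ has degree $1$ and $e^{\tau\cdot\beta}$ has degree $c\cdot\beta$. As $c$ is ample, it is polynomial in $\xi$ and the $e^{\tau_i}$.

\begin{nlemma}\label{lem:entire}
For every $A>0$, the sum $\sum_\beta A^{|\beta|}\|J_\beta^\alpha(\xi,-1)\|$ converges locally uniformly on $\cU$. The functions $Z^\alpha$ are holomorphic on $\CC^\rho\times\cU$.
\end{nlemma}

\begin{proof}
Let $S_\beta$ be the operator $\alpha\mapsto J^\alpha_\beta(\xi,-1)$. The differential equation in the direction $c$ expresses $(c\cdot\beta)S_\beta-[c\,\cup,S_\beta]$ in terms of a bounded number of $S_{\beta-\beta'}$, with $\beta'\neq0$ in a fixed finite set. The eigenvalues of $[c\,\cup,\,\cdot\,]$ have modulus less than $\frac12$. So $S_\beta$ is holomorphic on $\cU$ and $\|S_\beta\|\leq\frac{C}{|\beta|}\sum_{\beta'}\|S_{\beta-\beta'}\|$, which gives the first claim. The second follows, since $\Gamma_Y/\Gamma_E$ is a power series in characteristic classes which converges on $\cU$.
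\end{proof}

Let $\widetilde X\supset X$ be the full zero locus, and define $s_{\widetilde X}$ component by component. By \cite{KKP}, the virtual class of stable maps to $\widetilde X$ pushes forward to $\ev_1^*e(E)\,e(\cE')$. Also $\Gamma_{\widetilde X}$ is the restriction of $\Gamma_Y/\Gamma_E$. Therefore
\begin{equation}\label{eq:restrict}
Z^\alpha(c\log t;0)=\int_{\widetilde X}s_{\widetilde X}(t)\,\alpha .
\end{equation}

Finally, let $\cK=\ker(W\otimes\cO_Y\to E)$, of rank $\kappa$. Its total space
\[
\cX=\{(y,M)\in Y\times W: M(y)=0\}
\]
is the family of all zero loci. It is irreducible, so monodromy permutes the components of $\widetilde X$ transitively. In particular they all have the same numbers $g_\gamma$.

\section{Volumes of cones}\label{sect:vol}

Let a torus act diagonally on a vector space $U$, with non-zero weights $u_j$. For an invariant cycle $\Xi$ of pure dimension, put $\vol(\Xi)=[\Xi]/\prod_ju_j$, where $[\Xi]$ is its equivariant class. This is the integral of $1$ over $\Xi$, defined by localisation. It is additive, and it is unchanged by equivariant flat degeneration.

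A monomial order degenerates $\Xi$ to an \emph{initial cycle} $\sum_Im_IU_I$, where the $U_I$ are coordinate subspaces. Hence
\begin{equation}\label{eq:vol}
\vol(\Xi)=\sum_Im_I\prod_{j\in I}u_j^{-1},
\end{equation}
and $m_I\geq0$ if $\Xi$ is effective; see \cite[Chapter~8]{MS}. For an order which refines the degree, $\sum_Im_I=\deg\Xi$.

\begin{nlemma}\label{lem:cut}
Let $h:\Xi\to U'$ be an equivariant morphism from a variety to a representation. Suppose that $h^{-1}(0)$ is non-empty of codimension $\dim U'$. Then there is a non-zero effective cycle supported on $h^{-1}(0)$ with volume $e(U')\vol(\Xi)$.
\end{nlemma}

\begin{proof}
Take the Gysin pullback of $0\in U'$. The intersection is proper, so its multiplicities are positive \cite[Proposition~7.1]{Ful}.
\end{proof}

\begin{nlemma}\label{lem:product}
Split the coordinates as $U=U'\oplus U''$. Let $\Xi''\subset U''$ be an irreducible invariant variety. Let $\Xi\subset U'\times\Xi''$ be an invariant variety of pure dimension, each component of which dominates $\Xi''$. Let $\sum_Im_IU'_I$ be an initial cycle of the generic fibre. Then $\Xi$ degenerates equivariantly to the sum of $\sum_Im_I[U'_I\times\Xi'']$ and an effective cycle.
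\end{nlemma}

\begin{proof}
Regard the ideal of $\Xi$ as consisting of polynomials on $U'$ with coefficients in $\CC[\Xi'']$, and pass to the ideal of leading terms. This is the flat limit under a one-parameter group of diagonal matrices on $U'$. Taking leading terms commutes with passing to the fraction field of $\CC[\Xi'']$. So $U'_I\times\Xi''$ occurs in the limit with multiplicity $m_I$.
\end{proof}

We will use these lemmas for spaces of polynomials in a variable $x$, with coefficients in the $V_i$ and in $W$. An extra $\CC^*$, the \emph{loop rotation}, gives the coefficient of $x^k$ weight $k$; its equivariant parameter is set to $1$. Coordinates coming from $V_i$ are said to have \emph{colour} $i$.

\begin{defi}
We call $\xi\in\cU$ \emph{admissible} if it is real, all weights of $W$ are positive at $\xi$, and no weight of any $T_yY$ vanishes at $\xi$.
\end{defi}

Admissible parameters form a non-empty open set of real parameters. Fix one. To a coordinate $j$ of weight $u_j$ we attach a positive measure $\mu_j$ on $[0,\infty)^\rho$. If $j$ has colour $i$, then $\mu_j$ is the measure $e^{-u_js_i}ds_i$ on the $i$-th axis. If $j$ comes from $W$, then $\mu_j=u_j^{-1}\delta_0$. Let $\mu_I$ be the convolution of the $\mu_j$ for $j\in I$.

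Suppose that $\Xi$ is effective and is also invariant under scaling each colour separately. Put
\begin{equation}
\mu(\Xi):=\sum_Im_I\,\mu_I .
\end{equation}
The Laplace transform of $\mu(\Xi)$ at a large $p\in\RR^\rho$ is the volume of $\Xi$, computed after adding $p_i$ to the weights of colour $i$. So $\mu(\Xi)$ is a well-defined positive measure. It is additive, is invariant under equivariant degeneration, and takes products to convolutions.

Let $\PP(\Xi)$ be obtained from $\Xi$ by projectivising in each colour, and let $H_i$ be the hyperplane classes. On the open orthant,
\begin{equation}\label{eq:density}
\mu(\Xi)=\Big(\int_{\PP(\Xi)}e^{s\cdot H}\Big)\,ds .
\end{equation}
Indeed, it suffices to check this for coordinate subspaces. There it is the usual formula for a convolution of exponentials, and a subspace which misses a colour contributes zero to both sides.

\section{Rational curves in a moving zero locus}\label{sect:maps}

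Let $\cG_\beta=\overline M_{0,0}(Y\times\PP^1,(\beta,1))$ be the graph space. It is a smooth Deligne--Mumford stack. The maps $\PP^1\to Y$ form an irreducible dense open subset \cite{KP}. A point of $\cG_\beta$ consists of a \emph{main component} $f_0:\PP^1\to Y$, with trees of rational curves attached over distinct points $x_1,\dots,x_l\in\PP^1$.

Givental's morphism \cite{Giv}
\[
\cG_\beta\longrightarrow\PP_\beta:=\prod_i\PP\big(V_i[x]_{\leq\beta_i}\big)
\]
takes the polynomials $P=(P_i)$ representing $f_0$, and multiplies $P_i$ by a form vanishing at each $x_j$ to order the $L_i$-degree of the tree there. Thus it remembers only $f_0$, the points $x_j$ and the classes of the trees.

For $0\leq a\leq D$, let $W_{[a,D]}$ be the space of polynomials $M=\sum_{k=a}^DM_kx^k$ with $M_k\in W$. Let $\cE_{[a,D]}$ be the vector bundle on $\cG_\beta$ with fibre
\[
H^0\big(C,f^*E\otimes\cO(D\cdot\infty-a\cdot0)\big).
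\]
Evaluating $M$ along $f$ gives a section of $\cE_{[a,D]}$ over $\cG_\beta\times W_{[a,D]}$. Let $\cM^a_\beta$ be its zero locus. We always assume
\begin{equation}\label{eq:Dlarge}
D-a\geq c_1(Y)\cdot\beta .
\end{equation}

For a map $f:\PP^1\to Y$ of class $\beta$, the bundle $f^*\cK$ is a subbundle of a trivial bundle and has degree $-c_1(E)\cdot\beta$. So
\begin{equation}\label{eq:H1}
H^1(\PP^1,f^*\cK(j))=0\qquad\text{for }j\geq c_1(E)\cdot\beta-1 .
\end{equation}
Hence the section is transverse over the locus of maps from $\PP^1$. There $\cM^a_\beta$ is a vector bundle, whose total space has dimension $n+c\cdot\beta+(D+1-a)\kappa$.

\begin{defi}
Let $\widehat\cM^a_\beta\subset\bigoplus_iV_i[x]_{\leq\beta_i}\oplus W_{[a,D]}$ be the closure of the set of pairs $(P,M)$ such that $P$ represents a map $f:\PP^1\to Y$ of class $\beta$ and $M(x)$ vanishes at $f(x)$ for all $x$.

For a fixed point $y$, choose vectors $v_{i,y}\in V_i$ representing it. Let $\cB_\beta(y)$ be the closure of the set of such pairs with $a=1$ and $P_i(0)=v_{i,y}$. We regard $\cB_\beta(y)$ as a cone in the coordinates of positive degree in $x$, with the action on $V_i$ rescaled so that $v_{i,y}$ is fixed. It has dimension $c\cdot\beta+D\kappa$.
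\end{defi}

\subsection{Volumes and Gromov--Witten invariants}

\begin{nlemma}\label{lem:dim}
Let $\mathcal F$ be a locally closed set of maps $\PP^1\to Y$ of class $\beta_0\leq\beta$. Consider the points of $\cM^a_\beta$ whose main component lies in $\mathcal F$. Their image in $\PP_\beta\times W_{[a,D]}$ has dimension at most
\[
\dim\mathcal F+(D+1-a)\kappa-c_1(E)\cdot\beta_0+\tfrac12\,c\cdot(\beta-\beta_0).
\]
\end{nlemma}

\begin{proof}
Let $\Lambda\subset\cX$ be the set of $(y,M)$ such that the zero locus of $M$ contains a rational curve of $c$-degree $1$ through $y$. It is closed and $\sG$-invariant. Curves of anticanonical degree $1$ cannot cover a smooth variety, so $\Lambda\neq\cX$. Thus $\Lambda$ meets each fibre of $\cK$ in a proper closed subset.

Fix $f_0$, the classes of the trees, and the points $x_1,\dots,x_l$. Then $M$ lies in $H^0(f_0^*\cK(D-a))$, which has dimension $(D+1-a)\kappa-c_1(E)\cdot\beta_0$. We have $l\leq c\cdot\beta$. So by \eqref{eq:Dlarge} and \eqref{eq:H1}, this space surjects onto the sum of the fibres at the $x_j$.

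If the tree at $x_j$ has $c$-degree $1$, then the value of $M$ at $x_j$ lies in $\Lambda$. This cancels the one parameter $x_j$. Any other tree has $c$-degree at least $2$ and contributes at most one parameter.
\end{proof}

Put
\begin{equation}\label{eq:F}
I^a_\beta(s):=\int_{\cG_\beta}e(\cE_{[a,D]})\,e^{s\cdot H},\qquad F_\beta(y;\xi):=\frac{J_\beta(y;\xi[D],1)}{\Gamma_y(\xi[D])}.
\end{equation}

\begin{nprop}\label{prop:loc}
For admissible $\xi$, the measure $\mu(\widehat\cM^a_\beta)$ has density $I^a_\beta(s)/\prod_{k=a}^De_k(W)$ on the open orthant, and
\begin{equation}\label{eq:loc}
I^a_\beta(s)=\sum_y\frac{e_a(E_y)\,\Gamma_y(\xi[a])}{e_0(T_yY)}\sum_{\beta'\leq\beta}e^{s_y-s\cdot\beta'}J_{\beta'}(y;\xi[a],-1)\,F_{\beta-\beta'}(y;\xi).
\end{equation}
Moreover, as meromorphic functions of $\xi$,
\begin{equation}\label{eq:based}
F_\beta(y;\xi)=\Gamma_y(\xi)^{-1}\prod_{k=1}^De_k(W)\cdot\vol\cB_\beta(y).
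\end{equation}
\end{nprop}

\begin{proof}
The localised Euler class of the section is an equivariant class on $\cM^a_\beta$ of the expected dimension. Over the locus of maps from $\PP^1$ it is the fundamental class. Apply Lemma \ref{lem:dim} with $\mathcal F$ the set of all maps of a class $\beta_0\neq\beta$. It shows that the rest of $\cM^a_\beta$ has image of smaller dimension. So the class pushes forward to $[\PP(\widehat\cM^a_\beta)]$, and the first claim follows from \eqref{eq:density}.

A fixed point of loop rotation in $\cG_\beta$ has constant main component, a tree of class $\beta'$ over $0$, and a tree of class $\beta-\beta'$ over $\infty$. Moving and smoothing the nodes contribute $1/(z(z-\psi))$, with $z=-1$ at $0$ and $z=1$ at $\infty$. The class $H_i$ restricts to $L_i-\beta'_i$.

If the main component maps to $y$, then $\cE_{[a,D]}$ has a filtration with three kinds of pieces. These are $E_yx^k$ for $a\leq k\leq D$, the bundle $\cE'$ of the tree at $0$ with weights shifted by $a$, and the bundle $\cE'$ of the tree at $\infty$ with weights shifted by $D$. Since
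\[
\Gamma_y(\xi[D])\prod_{k=a+1}^De_k(E_y)=\Gamma_y(\xi[a]),
\]
localisation gives \eqref{eq:loc}.

For \eqref{eq:based}, take $a=1$ and restrict to stable maps with no tree over $0$ and with $f_0(0)=y$. This space is proper over the affine space $\{P_i(0)=v_{i,y}\}$. Apply Lemma \ref{lem:dim} with $\mathcal F$ the maps based at $y$, which has dimension $c_1(Y)\cdot\beta_0$. The localised Euler class then pushes forward to $[\cB_\beta(y)]$. The fixed points have only a tree over $\infty$, so
\[
\vol\cB_\beta(y)=J_\beta(y;\xi[D],1)\prod_{k=1}^D\frac{e_k(E_y)}{e_k(W)}.\qedhere
\]
\end{proof}

The same dimension count describes the quantum period.

\begin{nlemma}\label{lem:period}
Let $X$ be general and let $p\in X$ be very general. Consider the closure of the set of polynomials $P$ which represent a map $\PP^1\to X$ of class $\gamma$ and have a fixed value $P(0)$ over $p$. Its volume with respect to loop rotation is $g_\gamma$. In particular $g_\gamma\geq0$ and $T>0$.
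\end{nlemma}

\begin{proof}
Consider the graph space of $X$, with no tree over $0$ and with $f_0(0)=p$. By virtual localisation its virtual volume is $g_\gamma$.

Every map $\PP^1\to X$ through $p$ is free \cite[Theorem~II.3.11]{Kol}. So main components of class $\gamma_0$ form a smooth family of dimension $c\cdot\gamma_0$. The curves of degree $1$ sweep out a closed set which misses $p$. Hence, for a given $f_0$, a tree of degree $1$ can be attached at only finitely many points.

The locus with main component of class $\gamma_0\neq\gamma$ therefore has image of dimension at most $c\cdot\gamma_0+\frac12c\cdot(\gamma-\gamma_0)<c\cdot\gamma$. So the virtual class pushes forward to the fundamental class of the stated closure.

Finally, $X$ contains a free rational curve. By \eqref{eq:vol}, its multiple covers give $g_k\geq k^{-k}$ for infinitely many $k$.
\end{proof}

\subsection{Fixing a long jet}

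\begin{nlemma}\label{lem:deep}
There exist $b\in\NN^\rho$ with $b\geq\one$ and $\delta\in(0,\frac14)$ such that the following holds for all sufficiently small $\epsilon>0$ and all large $R$. Put $N=\lfloor\epsilon R\rfloor$ and suppose $|\beta_0-Rb|\leq3\delta R$. Then the maps $f$ of class $\beta_0$ with $f\equiv y$ modulo $x^{N+1}$ form a set of dimension at most $c_1(Y)\cdot\beta_0-nN$.
\end{nlemma}

\begin{proof}
On the open set where $H^1(f^*TY(-N-1))=0$, the map to $N$-jets is smooth, and the fibre has the stated dimension. The complement is $\sG$-invariant, so it suffices to show that it has codimension at least $nN$.

Let $\sL$ be the Levi quotient of $\sP$. A map $f$ pulls back $\sG\to Y$ to a $\sP$-bundle, and so gives an $\sL$-bundle on $\PP^1$. The resulting morphism to the stack of $\sL$-bundles is smooth, because
\[
H^0(\mathfrak g/\mathfrak p)\to H^1(\mathfrak p)\to H^1(\mathfrak l)
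\]
are both surjective. The $\sL$-bundle is induced from a cocharacter $\nu$. Maps of type $\nu$ have codimension $h^1(\mathfrak l)$, which is at least $\langle\alpha,\nu\rangle-1$ for every root $\alpha$ of $\sL$. The bundle $f^*TY$ is filtered by line bundles of degrees $\langle\alpha,\nu\rangle$, where $\alpha$ runs over the positive roots outside $\sL$.

Write $\nu=\nu'+\nu''$, with $\nu'$ central in $\sL$ and $\nu''$ in the span of the coroots of $\sL$. Then $\nu'$ is a linear function of $\beta_0$. Choose $b$ so that $\nu'(b)$ is a positive integer multiple of the sum of the fundamental coweights outside $\sL$. The entries of $b$ are then positive. For small $\delta$ we have $\langle\alpha,\nu'\rangle\geq R/2$ for all positive roots $\alpha$ outside $\sL$.

Take $\epsilon<\frac14$. If $H^1(f^*TY(-N-1))\neq0$, then $\langle\alpha,\nu\rangle<N$ for one of these roots, so $\langle\alpha,\nu''\rangle<-R/4$. Some root of $\sL$ then pairs with $\nu$ to at least $c'R$, where $c'>0$ depends only on $Y$. Now take $\epsilon<c'/n$.
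\end{proof}

From now on, fix $b,\delta,\epsilon$ as in the lemma, with $\epsilon<\min(1,\delta/2n)$. Let $R$ be a large integer, and put
\[
N=\lfloor\epsilon R\rfloor,\qquad D=KR,\qquad K=2\,c_1(Y)\cdot b+2 .
\]
Then \eqref{eq:Dlarge} holds for all $0\leq\beta\leq2Rb$ and $a\leq N+1$. Constants denoted $C$ are independent of $R$.

\begin{nprop}\label{prop:tail}
Suppose $|\beta-Rb|\leq2\delta R$. There is a non-zero effective cycle $\mathcal S$, supported on the locus in $\cB_\beta(y)$ where $f\equiv y$ and $M\equiv0$ modulo $x^{N+1}$, such that
\begin{equation}\label{eq:tail}
F_\beta(y;\xi)=\frac{\prod_\chi\Gamma(N+1+\chi)}{\prod_w\Gamma(N+1+w)}\prod_{k=N+1}^De_k(W)\cdot\vol(\mathcal S).
\end{equation}
\end{nprop}

\begin{proof}
Over the open cell around $y$, the space $\cX$ is equivariantly isomorphic to $T_yY\oplus\cK_y$. Each point of $\cB_\beta(y)$ defines a germ of a map to $\cX$ at $x=0$. Taking $N$-jets gives an equivariant morphism
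\[
\cB_\beta(y)\to\bigoplus_{k=1}^N(T_yY\oplus\cK_y)\,x^k .
\]
We claim that the fibre over $0$ has the expected dimension $c\cdot\beta+(D-N)\kappa-nN$.

Its points come from points of $\cM^{N+1}_\beta$ with $f_0\equiv y$ modulo $x^{N+1}$. Let $\mathcal F$ be the set of such $f_0$ of class $\beta_0$. By Lemma \ref{lem:dim}, we need
\[
\dim\mathcal F\leq c_1(Y)\cdot\beta_0-nN+\tfrac12c\cdot(\beta-\beta_0).
\]
If $|\beta-\beta_0|\leq\delta R$, this follows from Lemma \ref{lem:deep}. Otherwise the last term is at least $\delta R/2\geq nN$, and it follows from $\dim\mathcal F\leq c_1(Y)\cdot\beta_0$. This proves the claim.

Lemma \ref{lem:cut} now gives $\mathcal S$ with $\vol(\mathcal S)=\vol\cB_\beta(y)\prod_{k=1}^Ne_k(T_yY)e_k(\cK_y)$. Substitute this into \eqref{eq:based}, using $e_k(W)=e_k(\cK_y)e_k(E_y)$.
\end{proof}

\section{The Gamma class as a limit of volumes}\label{sect:gamma}

Let $F^0_\beta=F_\beta(y;0)$. By \eqref{eq:based} it is positive, and by homogeneity it is independent of $y$. We do not know the asymptotics of these numbers. Instead we average them over a window on which they behave like a geometric sequence.

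\begin{nlemma}\label{lem:window}
For large $R$ there exist $\sigma=c\log R-\ell\in\RR^\rho$ with $|\ell|\leq C$, and cubes of lattice points $\Omega^-\subset\Omega\subset\Omega^+$ contained in $\{|\beta-Rb|\leq2\delta R\}$, with the following properties. Put
\[
\Sigma=\sum_{\beta\in\Omega}e^{\sigma\cdot\beta}F^0_\beta,\qquad q_\beta=e^{\sigma\cdot\beta}F^0_\beta/\Sigma .
\]
\begin{enumerate}[label=(\roman*)]
\item If $|\beta'|\leq R^{1/4}$, then $\Omega^-\subset\Omega-\beta'\subset\Omega^+$.
\item $\sum_{\beta\in\Omega^+\setminus\Omega^-}q_\beta\to0$ as $R\to\infty$.
\item If $\beta\in\Omega$ and $0\leq\beta'\leq\beta$, then $q_{\beta-\beta'}\leq Ce^{C|\beta'|}$.
\end{enumerate}
\end{nlemma}

\begin{proof}
For $0\leq\beta\leq2Rb$, put
\[
a_\beta=R^{c\cdot\beta}F^0_\beta/D!^{\,r}=R^{c\cdot\beta}D!^{\,\kappa}\vol\cB_\beta(y)|_{\xi=0}.
\]
We first show that $|\log a_\beta|\leq CR$.

The variety $\cB_\beta(y)$ has dimension $d=c\cdot\beta+D\kappa$. It lies in a space whose weights at $\xi=0$ are integers in $[1,D]$, each occurring at most $m$ times, with $m$ fixed. It is a component of a set defined by equations of bounded degree in $O(R)$ variables. So its degree is at most $e^{CR}$, by B\'ezout's inequality. From \eqref{eq:vol},
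\[
D^{-d}\leq\vol\cB_\beta(y)|_{\xi=0}\leq e^{CR}\,m^d/d!\,.
\]
Using $d!\geq(c\cdot\beta)!\,D!^{\,\kappa}$ and $D!\geq(D/e)^D$, we get $|\log a_\beta|\leq CR$.

Let $\beta^*$ maximise $\log a_\beta-\frac AR|\beta-Rb|^2$ on $0\leq\beta\leq2Rb$. If the constant $A$ is large enough, then $|\beta^*-Rb|\leq\delta R$. Put $\ell=\frac{2A}R(\beta^*-Rb)$. Maximality says that
\begin{equation}\label{eq:gauss}
e^{\sigma\cdot\beta}F^0_\beta\leq e^{\sigma\cdot\beta^*}F^0_{\beta^*}\exp\Big(\frac AR|\beta-\beta^*|^2\Big).
\end{equation}

Consider the cubes centred at $\beta^*$ of radius $j\lceil R^{1/4}\rceil$, for $0\leq j\leq R^{1/4}$. The sum of $e^{\sigma\cdot\beta}F^0_\beta$ over such a cube increases with $j$. By \eqref{eq:gauss}, it increases by a total factor of at most $CR^{\rho/2}$. So for some $j$ the sums for $j+1$ and $j-1$ have ratio $1+o(1)$. Let $\Omega^-,\Omega,\Omega^+$ be the cubes for $j-1,j,j+1$. Then (i) and (ii) hold. Property (iii) follows from \eqref{eq:gauss}, as $|\beta-\beta^*|\leq C\sqrt R$ and $|\beta'|\leq CR$.
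\end{proof}

For $\beta\in\Omega^+$, put
\[
\phi_{\beta,y}(\xi):=R^{-r\lambda}e^{\sigma_y}F_\beta(y;\xi)/F^0_\beta .
\]

\begin{nlemma}\label{lem:laplace}
There are probability measures $\pi_{\beta,y}$ on the space of real linear forms in $\xi$, all supported in one compact set independent of $R$, such that
\[
\phi_{\beta,y}(\xi)=\int e^{\eta(\xi)}\,d\pi_{\beta,y}(\eta)+O(1/R).
\]
The error is uniform for $\beta\in\Omega^+$ and for real $\xi$ in any compact set.
\end{nlemma}

\begin{proof}
We divide \eqref{eq:tail} by its value at $\xi=0$ and treat the three factors in turn.

By Stirling's formula and \eqref{eq:Gammay}, the Gamma functions contribute $N^{r\lambda-c_y}(1+O(1/R))$. After multiplying by $R^{-r\lambda}e^{\sigma_y}$, this becomes $(R/N)^{c_y-r\lambda}e^{-\ell_y}(1+O(1/R))$. The leading term is the exponential of a bounded linear form.

The second factor is a product of $O(R)$ terms $1+u(\xi)/k$, with $k>N$ and $u$ a weight of $W$. It equals $e^{\eta(\xi)}(1+O(1/R))$, where $\eta=\sum u/k$ is bounded.

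The cycle $\mathcal S$ lies in the linear space where $M\equiv0$ and each $P_i$ is a scalar polynomial times $v_{i,y}$, modulo $x^{N+1}$. On this space, the coordinates of degree $k\leq N$ have weight exactly $k$. The other $O(R)$ coordinates have weights $k+u(\xi)$, with $k>N$ and $u$ in a fixed finite set. By \eqref{eq:vol}, the third factor is a convex combination of products of at most $O(R)$ terms $(1+u(\xi)/k)^{-1}$ with $k>N$. Each of these products has the same form as the second factor.
\end{proof}

We next recall Givental's recursion \cite{Giv}, in a form which involves the Gamma class.

\begin{nlemma}\label{lem:edge}
Let $y$ and $y'$ be joined by an invariant curve of class $\beta_w$, with tangent weight $w$ at $y$. Let $k\geq1$ with $k\beta_w\leq\beta$. At a general point of the hyperplane $w(\xi)=-k$,
\[
F_\beta(y;\xi)=F_{\beta-k\beta_w}(y';\xi).
\]
\end{nlemma}

\begin{proof}
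Replacing $\xi[D]$ by $\xi$, we may assume $D=0$. On the invariant curve, $TY$ and $E$ split into equivariant line bundles of non-negative degree. A summand of degree $d_u$ with weight $u$ at $y$ has weight $u-d_uw$ at $y'$. On the hyperplane, this is $u+kd_u$.

Compute $J_\beta(y;\xi,1)$ by localisation. No two weights of $T_yY$ are proportional. So the pole along $w+k=0$ comes only from maps whose marked point lies on the $k$-fold cover of our curve, where $\psi=-w/k$.

On this cover, the sections of a summand which vanish at the marked point have weights $u-jw/k$ for $1\leq j\leq kd_u$. On the hyperplane these equal $u+j$. Exactly one of them is identically zero, namely the one with $u=w$ and $j=k$. In the localisation formula it is omitted, and its place is taken by $k(1-\psi)=w+k$, where $k$ is the order of the group of deck transformations. The rest of the stable map, together with the node, contributes $J_{\beta-k\beta_w}(y';\xi,-w/k)$. Hence $J_\beta(y;\xi,1)$ has the same polar part as
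\[
\frac{\prod_\chi\prod_{j=1}^{kd_\chi}(\chi+j)}{\prod_u\prod_{j=1}^{kd_u}(u+j)}\,J_{\beta-k\beta_w}(y';\xi,1),
\]
where $u$ runs over the weights of $T_yY$.

Now divide by $\Gamma_y(\xi)$, which has a simple pole on the hyperplane. The regular part drops out, and the prefactor becomes
\[
\frac{\prod_\chi\Gamma(1+\chi+kd_\chi)}{\prod_u\Gamma(1+u+kd_u)}=\Gamma_{y'}(\xi)^{-1}.\qedhere
\]
\end{proof}

Pass to a subsequence of $R$ along which, for each $y$, the probability measures $\sum_{\beta\in\Omega}q_\beta\pi_{\beta,y}$ converge weakly. All limits below are taken along this subsequence.

\begin{nprop}\label{prop:rigid}
There is a positive function $\Phi$, \emph{independent of $y$}, such that for every fixed $\beta'$ and every real $\xi$,
\begin{equation}\label{eq:Phi}
\lim_{R\to\infty}\sum_{\beta\in\Omega-\beta'}q_\beta\,\phi_{\beta,y}(\xi)=\Phi(\xi).
\end{equation}
\end{nprop}

\begin{proof}
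By Lemmas \ref{lem:window} and \ref{lem:laplace}, the limit exists and does not depend on $\beta'$. Call it $\Phi_y(\xi)$. It is the Laplace transform of a compactly supported probability measure.

Let $y,y',w$ be as in Lemma \ref{lem:edge}. We have $\sigma_y-\sigma_{y'}=(\sigma\cdot\beta_w)\,w$. So on the hyperplane $w=-k$,
\[
q_\beta\,\phi_{\beta,y}=q_{\beta-k\beta_w}\,\phi_{\beta-k\beta_w,y'} .
\]
This holds on any given compact part of the hyperplane once $R$ is large, since both sides are then continuous there by \eqref{eq:tail}. Summing over $\beta\in\Omega$ gives $\Phi_y=\Phi_{y'}$ on $\{w=-k\}$, for every $k\geq1$.

Choose real $\xi'$ and $\xi''$ with $w(\xi')=0$ and $w(\xi'')=-1$. The function $v\mapsto(\Phi_y-\Phi_{y'})(\xi'+v\xi'')$ has the form $\int e^{v\theta}d\nu(\theta)$, where $\nu$ is a compactly supported signed measure on $\RR$. It vanishes for $v=1,2,\dots$. So $e^\theta\nu$ annihilates all polynomials in $e^\theta$, and $\nu=0$ by the Weierstrass approximation theorem. Thus $\Phi_y=\Phi_{y'}$. Any two fixed points are joined by a chain of invariant curves, which finishes the proof.
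\end{proof}

In view of \eqref{eq:F}, this is an Ap\'ery-like limit: suitably averaged coefficients of a twisted $J$-function converge to a scalar multiple of the Gamma class. We now insert it into \eqref{eq:loc}. For fixed $a\geq0$ and a fixed effective class $\gamma$, put
\begin{equation}
Z_R^{a,\gamma}(\tau):=\frac{R^{-r\lambda}}\Sigma\sum_{\beta\in\Omega-\gamma}e^{\sigma\cdot\beta}\,I^a_\beta(\sigma-\tau).
\end{equation}

\begin{nprop}\label{prop:limit}
Let $\xi$ be admissible. Then $Z_R^{a,\gamma}(\tau)\to\Phi(\xi)Z(\tau;\xi[a])$ for each real $\tau$, and $Z(\tau;\xi[a])\geq0$. Moreover,
\begin{equation}\label{eq:uniform}
\int_{\tau\leq0}e^{\one\cdot\tau}Z^{0,0}_R(\tau)\,d\tau\leq C .
\end{equation}
\end{nprop}

\begin{proof}
By \eqref{eq:loc},
\[
Z_R^{a,\gamma}(\tau)=\sum_y\frac{e_a(E_y)\Gamma_y(\xi[a])}{e_0(T_yY)}\sum_{\beta'}e^{-\tau_y+\tau\cdot\beta'}J_{\beta'}(y;\xi[a],-1)\,\Psi_R(y,\beta'),
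\]
where
\[
\Psi_R(y,\beta')=\frac{R^{-r\lambda}e^{\sigma_y}}\Sigma\sum_{0\leq\beta\in\Omega-\gamma-\beta'}e^{\sigma\cdot\beta}F_\beta(y;\xi).
\]
Replacing $\Psi_R$ by $1$ gives the fixed point formula for $Z(\tau;\xi[a])$. By Proposition \ref{prop:rigid}, $\Psi_R(y,\beta')\to\Phi(\xi)$.

We claim that $|\Psi_R(y,\beta')|\leq Ce^{C|\beta'|}$. If $|\gamma+\beta'|\leq R^{1/4}$, then $\Psi_R$ is bounded, by Lemmas \ref{lem:window} and \ref{lem:laplace}. In general, \eqref{eq:vol} and \eqref{eq:based} give $|F_\beta(y;\xi)|\leq R^CF^0_\beta$. This is because each weight $k$ occurs a bounded number of times, is changed by a bounded amount, and stays at least $k/2$. So Lemma \ref{lem:window}(iii) gives $|\Psi_R|\leq R^Ce^{C|\beta'|}$. When $|\gamma+\beta'|>R^{1/4}$, the power of $R$ can be absorbed in the exponential. This proves the claim.

The convergence now follows from Lemma \ref{lem:entire} and dominated convergence. For $\tau\leq0$ the same bounds give $|Z^{0,0}_R(\tau)|\leq C\max_ye^{-\tau_y}\leq Ce^{-\one\cdot\tau/4}$, which implies \eqref{eq:uniform}. Finally, $Z_R^{a,\gamma}(\tau)\geq0$ for $\tau<\sigma$, by Proposition \ref{prop:loc}. Since all entries of $\sigma$ tend to infinity, the limit is non-negative.
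\end{proof}

\section{Gluing on the curves of the quantum period}\label{sect:glue}

In this section we prove Theorem \ref{thm:ineq}. Let $\widehat Y\subset\prod_i(V_i\setminus0)$ be the $(\CC^*)^\rho$-bundle over $Y$, so that $\widehat Y=\sG/[\sP,\sP]$. Put $\widehat\cX=\widehat Y\times_Y\cX$. The lowest and the highest coefficients of a pair $(P,M)$ each define a point of $\widehat\cX$. We call these the two \emph{ends} of the pair.

Let $\widehat T$ be the bundle on $Y$ obtained as the quotient of $T\widehat Y$ by $(\CC^*)^\rho$. Its fibre at $y$ is $\mathfrak g/[\mathfrak p_y,\mathfrak p_y]$. First-order deformations of the polynomials $P$ representing $f$ are the sections of $f^*\widehat T$.

\begin{nlemma}\label{lem:connect}
There exist $\gamma_0\geq\one$ and $a>c_1(E)\cdot\gamma_0$ with the following property. Let $\Xi_2$ be the variety of pairs $(P,M)$ such that $P$ represents a map $f$ of class $\gamma_0$, and $M\in W_{[0,a]}$ vanishes along $f$. Then the two ends define a dominant map $\Xi_2\to\widehat\cX\times\widehat\cX$.
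\end{nlemma}

\begin{proof}
The subspaces $[\mathfrak p_y,\mathfrak p_y]$ span an ideal of $\mathfrak g$ containing a maximal nilpotent subalgebra, so they span $\mathfrak g$. Choose finitely many points in an open cell of $Y$ for which they already span, and which have distinct images in each $\PP(V_i)$. By polynomial interpolation there is a map $f$ through these points. Its class $\gamma_0$ satisfies $\gamma_0\geq\one$.

The bundle $f^*\widehat T$ is a quotient of $\mathfrak g\otimes\cO$. A non-zero map $f^*\widehat T\to\cO$ would give a non-zero functional on $\mathfrak g$ killing every $[\mathfrak p_{f(x)},\mathfrak p_{f(x)}]$. So $f^*\widehat T$ is ample, and $H^1(f^*\widehat T(-2))=0$. For $a>c_1(E)\cdot\gamma_0$ we also have $H^1(f^*\cK(a-2))=0$, by \eqref{eq:H1}. Hence the map to the two ends is smooth at the points over $f$.
\end{proof}

Fix such $\gamma_0$ and $a$, and fix an admissible $\xi$.

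\begin{nprop}\label{prop:glue}
Let $\gamma$ be effective, let $R$ be large and let $\beta\in\Omega$. Put $\beta''=\beta-\gamma-\gamma_0$. There is a positive measure $\theta$ on $[0,\infty)^\rho$ such that
\begin{equation}\label{eq:glue}
\mu(\widehat\cM^0_\beta)\geq\theta*\big(e^{-s\cdot(\gamma+\gamma_0)}\mu(\widehat\cM^a_{\beta''})\big)
\end{equation}
and, for all $\tau\geq0$,
\begin{equation}\label{eq:theta}
\int_{s\geq\tau}e^{-\one\cdot s}\,d\theta(s)\geq\frac{g_\gamma\,e^{-2\,\one\cdot\tau}}{C(1+|\gamma|)^C}.
\end{equation}
The constant $C$ is independent of $\gamma$, $\beta$ and $R$.
\end{nprop}

\begin{proof}
We may assume $g_\gamma>0$. Let $\Xi_1$ be the variety of pairs $(P,M_0)$, where $M_0\in W$ is a transverse section and $P$ represents a free map of class $\gamma$ into its zero locus. Let $\Xi_2$ be as in Lemma \ref{lem:connect}. Let $\Xi_3\subset\widehat\cM^a_{\beta''}$ be the open set where $P$ represents a map of class $\beta''$. Each end defines a smooth map from $\Xi_1$, and from $\Xi_3$, to $\widehat\cX$.

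Form the fibre product
\[
\Xi=\Xi_1\times_{\widehat\cX}\Xi_2\times_{\widehat\cX}\Xi_3,
\]
matching the highest end of each pair with the lowest end of the next. Concatenating coefficients embeds $\Xi$ in $\bigoplus_iV_i[x]_{\leq\beta_i}\oplus W_{[0,D]}$. It has pure dimension
\[
\dim\widehat\cX+c\cdot\gamma+(c\cdot\gamma_0+a\kappa)+(c\cdot\beta''+(D-a)\kappa)=\dim\widehat\cM^0_\beta .
\]

\emph{Step 1: $\Xi$ lies in a flat limit of $\widehat\cM^0_\beta$.} Let $\mathcal C\to\mathbb A^1_\varepsilon$ be the toric degeneration of $\PP^1$ to a chain $C_1\cup C_2\cup C_3$, whose components have coordinates $x/\varepsilon^2$, $x/\varepsilon$ and $x$. Consider a line bundle on $\mathcal C$ with non-negative degrees $(d_1,d_2,d_3)$ on the chain. Its sections have a basis $\varepsilon^{\varphi(k)}x^k$ for $0\leq k\leq d_1+d_2+d_3$. Here $\varphi$ has slopes $-2,-1,0$ on consecutive intervals of lengths $d_1,d_2,d_3$. On the chain, a section is a triple of polynomials with matching ends, and its coefficients in this basis are their concatenation.

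Twist $\widehat\cX$ by such line bundles. We use degrees $(\gamma_i,\gamma_{0,i},\beta''_i)$ for colour $i$, and the line bundle $\mathcal N$ of degrees $(0,a,D-a)$ for $W$. This gives a smooth fibre bundle over $\mathcal C$, and a point of $\Xi$ is a section of it over the chain.

Let $\mathcal V$ be the vertical tangent bundle along this section. On $C_2$ and $C_3$, it is an extension of the globally generated bundle $f^*\widehat T$ by $f^*\cK\otimes\mathcal N$. On $C_1$, it is an iterated extension of trivial bundles and of the pullback of the tangent bundle of the zero locus of $M_0$. By \eqref{eq:H1} and freeness, $H^1(\mathcal V|_{C_j}(-1))=0$ for each $j$. So $H^1(\mathcal V)=0$, and the section extends to nearby fibres.

The extension gives points of $\widehat\cM^0_\beta$. After their coefficients are multiplied by $\varepsilon^{-\varphi(k)}$, they converge to the given point of $\Xi$. So $\Xi$ lies in the flat limit of $\widehat\cM^0_\beta$ under this one-parameter group of diagonal matrices. As the dimensions agree, $\mu(\widehat\cM^0_\beta)\geq\mu(\overline\Xi)$.

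\emph{Step 2: splitting off the factors.} Since $\gamma_0\geq\one$ and $a\geq1$, the coordinates of $\Xi_1$ and $\Xi_3$ are disjoint. The remaining coordinates are bounded in number, and their weights are $O(1+|\gamma|)$. By Lemma \ref{lem:connect}, $\Xi$ dominates $\Xi_{1,j}\times\Xi_3$ for each component $\Xi_{1,j}$ of $\Xi_1$. The coordinates of $\Xi_3$ of colour $i$ have been shifted in degree by $\gamma_i+\gamma_{0,i}$, which multiplies its measure by $e^{-s\cdot(\gamma+\gamma_0)}$. So Lemma \ref{lem:product} gives \eqref{eq:glue} with
\[
\theta=\sum_j\mu_{I_j}*\mu(\overline{\Xi_{1,j}}),
\]
where each $I_j$ is a set of remaining coordinates.

\emph{Step 3: estimating $\theta$.} Apply Lemma \ref{lem:product} again, to the projection of $\overline{\Xi_{1,j}}$ to its lowest end. Let $\sum_Im_{j,I}U_I$ be an initial cycle of the generic fibre. Write $k_l\geq1$ for the degree in $x$ of a coordinate $l\in I$. By Lemma \ref{lem:period},
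\[
\sum_{j,I}m_{j,I}\prod_{l\in I}k_l^{-1}=g_\gamma .
\]
Fix a subspace $U_{I_0}$ in an initial cycle of the closure of $\widehat\cX$ which involves every colour. One exists because $\cX$ is non-empty. Then
\[
\theta\geq\sum_{j,I}m_{j,I}\,\mu_{I_j}*\mu_I*\mu_{I_0}.
\]

We integrate each factor against $e^{-\one\cdot s}$. The factor $\mu_{I_j}$ gives at least $C^{-1}(1+|\gamma|)^{-C}$. The factor $\mu_I$ gives at least
\[
\prod_{l\in I}(k_l+2)^{-1}\geq C^{-1}(1+|\gamma|)^{-C}\prod_{l\in I}k_l^{-1},
\]
because each value $k_l\leq|\gamma|$ occurs a bounded number of times. The factor $\mu_{I_0}$, integrated only over $s\geq\tau$, gives at least $C^{-1}e^{-2\,\one\cdot\tau}$. This holds because $I_0$ contains a coordinate of each colour, whose weight has modulus less than $\frac14$. All these measures are supported in $s\geq0$, so \eqref{eq:theta} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
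We prove the theorem at the parameters $\xi[a]$, with $\xi$ admissible. Non-negativity is part of Proposition \ref{prop:limit}.

Integrate \eqref{eq:glue} against $e^{-\one\cdot(s-\sigma)}$ over $s\geq\sigma$. Multiply by $\Sigma^{-1}R^{-r\lambda}e^{\sigma\cdot\beta}\prod_{k=0}^De_k(W)$ and sum over $\beta\in\Omega$. By Proposition \ref{prop:loc}, the left side becomes the integral in \eqref{eq:uniform}.

On the right, write the variable of the second measure as $\sigma-\tau$, and keep only the range $0\leq\tau<\sigma$. The variable $s$ of $\theta$ is then subject to $s\geq\tau$. Using \eqref{eq:theta}, we find
\[
\prod_{k=0}^{a-1}e_k(W)\cdot g_\gamma\int_{0\leq\tau<\sigma}e^{\tau\cdot(\gamma+\gamma_0-\one)}Z_R^{a,\gamma+\gamma_0}(\tau)\,d\tau\leq C(1+|\gamma|)^C ,
\]
with $C$ independent of $\gamma$ and $R$. Recall that $\gamma_0\geq\one$. Letting $R\to\infty$, the theorem follows from Proposition \ref{prop:limit} and Fatou's lemma.
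\end{proof}

\section{Proof of the modified Gamma Conjecture $1$}\label{sect:proof}

Choose a homogeneous basis $\alpha_j$ of $H^*_\TT(Y)$ over $\CC[\xi]$, and let $v(\tau;\xi)$ be the vector with entries $Z^{\alpha_j}(\tau;\xi)$. Restrict to $\tau=c\log t$ and divide the $j$-th entry by $t^{\deg\alpha_j}$, using complex degrees. By homogeneity, \eqref{eq:qde} becomes
\begin{equation}\label{eq:ode}
\frac{d\tilde v}{dt}=-\big(A_0+B(t,\xi)\big)\tilde v .
\end{equation}
Here $A_0$ is a constant matrix \emph{independent of $\xi$}, and $B$ is a polynomial in $\xi$ and $1/t$ which is divisible by $1/t$.

We use two standard facts about such systems \cite[Chapter~IV]{Cop}. First, each non-zero solution has an \emph{exponent} $\lim_{t\to\infty}t^{-1}\log\|\tilde v(t)\|$. We give the zero solution exponent $-\infty$. Second, suppose that $T'$ is not the real part of an eigenvalue of $A_0$. Then the solutions with exponent less than $-T'$ form a graph over the corresponding spectral subspace of $A_0$. This graph is constructed by a contraction on $[t_0,\infty)$, so it depends holomorphically on $\xi$.

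\begin{nlemma}\label{lem:vector}
Let $\xi$ be as in Theorem \ref{thm:ineq}, and suppose that the numbers $c_y$ are distinct. Then $v(c\log t;\xi)$ has exponent at most $-T$.
\end{nlemma}

\begin{proof}
Let $0<T'<T$. For infinitely many $k$ we have $g_k\geq T'^k/k!$. For each such $k$ there is a class $\gamma$ with $c\cdot\gamma=k$ and $g_\gamma\geq g_k/(k+1)^\rho$. Put $t=k/T'$. Theorem \ref{thm:ineq} and Stirling's formula give
\begin{equation}\label{eq:small}
\int_{\tau\geq c\log t}Z(\tau;\xi)\,d\tau\leq\frac{C(1+k)^C}{g_\gamma t^k}\leq t^Ce^{-T't}
\end{equation}
along a sequence $t\to\infty$.

By \eqref{eq:qde}, the vector $\mathbf z$ of derivatives $\partial_c^jZ$, for $0\leq j<\dim H^*(Y)$, equals $Qv$. Here $Q$ is a matrix of polynomials in the $e^{\tau_i}$. When all $e^{\tau_i}=0$, it expresses the powers of $-c$ in the basis $\alpha_j$. It is then invertible, as the $c_y$ are distinct. So $\det Q$ restricts to a non-zero polynomial in $t$ on the line $\tau=c\log t$.

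Consider the cube $c\log t+[0,t^{-m}]^\rho$, where $m$ is a large constant. For large $t$, the entries of $Q^{-1}$ and their derivatives of each fixed order are bounded on the cube by powers of $t$. By \eqref{eq:qde}, the vector $v$ differs there from $v(c\log t)$ by at most $\frac12\|v(c\log t)\|$.

Let $\zeta\geq0$ be a bump function on the cube with integral $1$, whose derivatives are bounded by powers of $t$. Integrating by parts and using $Z\geq0$, we obtain
\[
\tfrac12\|v(c\log t)\|\leq\Big\|\int\zeta\,Q^{-1}\mathbf z\,d\tau\Big\|\leq t^C\int_{\tau\geq c\log t}Z\,d\tau .
\]
The exponent is a limit, so by \eqref{eq:small} it is at most $-T'$. Now let $T'\to T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement is deformation invariant, so we may take the section to be general.

Let $T'<T$, with $T'$ not the real part of an eigenvalue of $A_0$. By Lemma \ref{lem:entire} and the second fact above, the set of $\xi\in\cU$ for which $v(c\log t;\xi)$ has exponent less than $-T'$ is a closed analytic subset. An ample class separates the fixed points of $Y$ for general $\xi$. So by Lemma \ref{lem:vector}, this subset contains a non-empty open set of real parameters. As $\cU$ is connected, the subset is all of $\cU$, and in particular it contains $\xi=0$. By \eqref{eq:restrict},
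\begin{equation}\label{eq:ambient}
\int_{\widetilde X}s_{\widetilde X}(t)\,\alpha=O(e^{-T't})\qquad\text{for all }\alpha\in H^*(Y)\text{ and all }T'<T .
\end{equation}

We next pass from ambient classes to all classes. There is nothing to do if $E=0$. Otherwise $\widetilde X$ is a smooth fibre of $\PP(\cK)\to\PP(W)$. By \eqref{eq:sX} and deformation invariance, $s_{\widetilde X}(t)$ is invariant under monodromy. Deligne's invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{Del} identifies the invariant classes with the image of $H^*(\PP(\cK))$. This is the image of $H^*(Y)$, since the hyperplane class of $\PP(W)$ vanishes on a fibre.

The monodromy representation is semisimple \cite[Th\'eor\`eme~4.2.6]{Del}, so the Poincar\'e pairing is non-degenerate on the invariant classes. Hence \eqref{eq:ambient} gives $\|s_X(t)\|=O(e^{-T't})$ for all $T'<T$.

Finally, Chen \cite{Chen} proved that the quantum connection of a closed monotone symplectic manifold is of unramified exponential type. By the asymptotic existence theorem \cite{Was}, it therefore has a fundamental solution on the positive ray of the form $\Theta(t)e^{-t\Delta}$. Here $\Delta$ is a constant diagonal matrix, and $\Theta$ and $\Theta^{-1}$ have at most polynomial growth. A solution which is $O(e^{-T't})$ for all $T'<T$ involves only entries of $\Delta$ with real part at least $T$. So it is $O(t^me^{-Tt})$ for some $m$.
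\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
Under the spectral assumption, the flat sections which are $O(t^me^{-Tt})$ form a line. It is spanned by the section attached to the principal asymptotic class of $X$ \cite[Proposition~3.3.1 and Remark~3.1.9]{GGI}. By Theorem \ref{thm:main}, this class is $\Gamma_X$. The principal asymptotic class is also the limit of $[J(t)]$ in $\PP(H^*(X))$ as $t\to\infty$, by \cite[Corollary~3.6.9]{GGI} and \cite[Proposition~3.8]{GI}. This gives \eqref{eq:limit}.
\end{proof}

\end{document}
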